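\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsfonts,amssymb,amsmath,amsthm,algorithm,algorithmic}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\poly}{{\rm poly}}
\newcommand{\MM}{{\rm MM}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\hO}{\hat{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{Directed Multi-Source Shortest Paths via Ordered Partitions\\ and Rectangular Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G=(V,E,w)$ be an $n$-vertex graph with weights in $[1,W]$, and let $S$ be a set of $n^r$ sources. Elkin and Neiman showed that when $G$ is undirected and $\eps>0$ is constant, $(1+\eps)$-approximate shortest paths for $S\times V$ can be found in $n^{\omega(r)+o(1)}$ time, which is the cost of a single $n^r\times n\times n$ matrix product.

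We obtain the same exponent for \emph{directed} graphs, for every $0<r\le 1$. Our algorithm is randomized and takes $n^{\omega(r)+o(1)}\eps^{-2}\log W$ time. For constant $\eps$ and polynomial weights it handles $\sqrt n$ sources in $n^{2+o(1)}$ time, where the previous bound was $n^{9/4+o(1)}$. In general digraphs the exponent $\omega(r)$ was known only for reachability, and lowering it would require a faster algorithm for rectangular Boolean products.

For undirected graphs we give a deterministic algorithm with running time $n^{\omega(r)+o(1)}\eps^{-1}\log W$. It also finds exact distances in $Wn^{\omega(r)+o(1)}$ time when the weights are integers, a bound previously achieved only with randomization.
\end{abstract}

\section{Introduction}

We are given a graph $G=(V,E,w)$ with $n$ vertices and weights in $[1,W]$, where $W\ge2$, and a set $S\subseteq V$ of $n^r$ sources, for a constant $0<r\le1$. The \emph{$(1+\eps)$-approximate shortest paths} problem (henceforth, $(1+\eps)$-ASP) for $S\times V$ asks, for each $s\in S$ and $v\in V$, for a number between the distance $d(s,v)$ and $(1+\eps)d(s,v)$.

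The natural benchmark is $n^{\omega(r)}$, where $\omega(r)$ is the exponent of multiplying an $n^r\times n$ matrix by an $n\times n$ one. A Boolean product of this shape can be read off approximate $S\times V$ distances in a graph with three layers \cite{DHZ00}. Elkin and Neiman \cite{EN22} reached the benchmark for undirected graphs. Their main theorem gives, for any $\kappa\ge1$, running time
\begin{equation}\label{eq:EN}
\tO\big(n^{\omega(r)}\cdot(\kappa/\eps)^{O(\kappa)}+|E|\cdot n^{1/\kappa}\big).
\end{equation}
We extend this theorem to directed graphs, and improve its dependence on $\eps$ for undirected ones. The two settings are discussed in turn below. All our algorithms are centralized.

\subsection{Directed Graphs}

Running Dijkstra's algorithm from each source takes $O(n^{2+r})$ time on dense graphs. Zwick \cite{Z02} approximates all distances of a digraph in $\tO(n^\omega\eps^{-1}\log W)$ time, where $\omega=\omega(1)$. The algorithm of \cite{EN22} performs one matrix product for each hop of a hopset. This does not carry over to digraphs, where the known fast hopset constructions have polynomial hopbound (see, e.g., \cite{CFR20,ABGS26}).

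Elkin and Trehan \cite{ET25} solved $S\times V$ \emph{reachability} in $\tO(n^{1+2\omega(r)/3})$ time. They also obtained approximate distances in restricted families, such as digraphs with small separators. Kogan and Parter \cite{KP26} and Saha, Xu and Ye \cite{SXY26} then lowered the exponent for reachability to $\omega(r)$. The latter paper also computes exact $S\times V$ distances in unweighted DAGs. Its cost is that of an $n^r\times n\times n$ distance product in which one factor has entries as large as $n$, and for general $r$ such a product is not known to have exponent $\omega(r)$. Thus, although approximate distance problems can be reduced to DAGs \cite{HJS26}, the benchmark had not been reached even there. For general dense weighted digraphs we know of no stated bound below $\min\{n^{2+r},n^\omega\}$.

Our main result (Theorem~\ref{thm:main}) is a randomized algorithm for $(1+\eps)$-ASP for $S\times V$ in arbitrary weighted digraphs, with running time
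\[
n^{\omega(r)+o(1)}\cdot\eps^{-2}\cdot\log W .
\]
The proof does not depend on the numerical value of $\omega(r)$. Following the bound $\omega\le9/4$ of \cite{Ope26}, Uzna\'nski \cite{Uzn26} showed that $\omega(r)=2$ for $r\le1/2$, and that $\omega(r)\le1+r+\frac1{4r}$ for $r\ge1/2$. Table~\ref{table:dir} lists the resulting running times.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
Sources & Theorem~\ref{thm:main} & Better of Dijkstra and \cite{Z02}\\ \hline
$n^{0.1}$ & $n^{2}$ & $n^{2.1}$\\ \hline
$n^{0.2}$ & $n^{2}$ & $n^{2.2}$\\ \hline
$n^{0.25}$ to $n^{0.5}$ & $n^{2}$ & $n^{2.25}$\\ \hline
$n^{0.6}$ & $n^{2.017}$ & $n^{2.25}$\\ \hline
$n^{0.7}$ & $n^{2.058}$ & $n^{2.25}$\\ \hline
$n^{0.8}$ & $n^{2.113}$ & $n^{2.25}$\\ \hline
$n^{0.9}$ & $n^{2.178}$ & $n^{2.25}$\\ \hline
$n$ & $n^{2.25}$ & $n^{2.25}$\\ \hline
\end{tabular}
\caption{$(1+\eps)$-ASP for $S\times V$ in dense weighted digraphs, for constant $\eps$ and $W=\poly(n)$. Factors of $n^{o(1)}$ are omitted.}\label{table:dir}
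\end{table}

\subsection{Undirected Graphs}

In \eqref{eq:EN}, the degree of the polynomial in $1/\eps$ grows with $\kappa$. We give a deterministic algorithm that uses no hopsets and runs in $n^{\omega(r)+o(1)}\eps^{-1}\log W$ time (Theorem~\ref{thm:undir}). So the linear dependence on $1/\eps$ that \cite{Z02} has for $r=1$ holds for all $r$. Unlike \eqref{eq:EN}, our bounds keep a factor of $\log W$. It is absorbed in $n^{o(1)}$ whenever $W\le 2^{n^{o(1)}}$.

For integer weights, the same algorithm computes exact distances in $Wn^{\omega(r)+o(1)}$ time. Saha, Xu and Ye \cite{SXY26} obtained this bound using a randomized graph decomposition, and left its derandomization open. Our algorithm uses a different decomposition, which is deterministic.

\subsection{Technical Overview}

Let $\MM(p,q,q')$ be the cost of a $p\times q\times q'$ product. For reachability in a DAG, one can recurse on the first half of a topological order, cross to the second half by one product, and recurse there (cf.\ \cite{KP26,SXY26}). For distances, each product introduces a rounding error. At the level of the recursion that has $t$ blocks, a path may cross all of them, so the precision must grow by a factor of $t$. We can gain a factor of $g$ in precision by using $g$ times as many rows (Lemma~\ref{lem:mixed}), and the level then costs $t\cdot\MM(n^rg,n/t,n/t)$. The choice $g=t$ is too expensive in general. For $r=0.8$ and $t=n^{0.1}$, current bounds give $n^{2.125}$, while the target is $n^{2.1125}$. However, a convexity argument shows that $g=\sqrt t$ is always affordable (Lemma~\ref{lem:convex}).

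Our main tool is an ordering of an arbitrary digraph that achieves this square root (Theorem~\ref{thm:partition}). Call a path \emph{thin} if few vertices can be visited by a short detour from it. With constant probability, a short thin path never returns to an earlier part of our ordering, and meets only $\sqrt t\cdot n^{o(1)}$ of the $t$ blocks at every level. A path that is not thin passes close to a vertex of a small random sample. We compute distances to and from the sample recursively, and route such paths through it.

The construction builds on several earlier ideas. The square root, and the distinction between bridges and other vertices related to a path, come from the shortcut constructions of Fineman \cite{Fin18} and Jambulapati, Liu and Sidford \cite{JLS19}, which Cao, Fineman and Russell \cite{CFR20} extended to hopsets. Our Claim~\ref{claim:tube} is a metric counterpart of their argument that a random pivot eliminates many related vertices. Ashvinkumar et al.\ \cite{ABGS26} combine this line of work with matrix multiplication for parallel single-source reachability. In place of pivot labels we use one real-valued potential. It is built from distances to and from a sample, in the spirit of betweenness reduction \cite{Fin24}.

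We refine the level sets of the potential by the ball carving of \cite{CKR04}, implemented with Cohen's least-element lists \cite{Coh97}. Related directed partitions appear in \cite{Li25,Roh26}. Routing through sampled vertices goes back to \cite{UY91}.

In the undirected algorithm, the search from a source pauses until enough other sources need the same cluster, and one product then serves them all. This batching idea appears in \cite{SXY26}. We apply it to clusters obtained by Awerbuch's ball growing \cite{Awe85} within each weight class, and relax edges in buckets, much as in \cite{MS03}.

\subsection{Organization}

Section~\ref{sec:prel} collects the facts we need about matrix products. Section~\ref{sec:part} constructs the ordering, and Section~\ref{sec:dir} uses it to prove the main theorem. Section~\ref{sec:undir} treats undirected graphs and depends only on Section~\ref{sec:prel}.

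\section{Preliminaries}\label{sec:prel}

We assume that $n$ is sufficiently large. The notation $\tO$ hides polylogarithmic factors, $\hO$ hides $n^{o(1)}$ factors, and $\log$ has base 2. Arithmetic on weights, including rounding, has unit cost. We write $w(P)$ for the length of a path $P$, and $d_X$ for the distance in the induced subgraph $G[X]$.

\paragraph{Matrix Multiplication.}
Let $\omega(a,b,c)$ be the exponent, over the rationals, of an $n^a\times n^b\times n^c$ product, so that $\omega(r)=\omega(r,1,1)$. This function is symmetric, monotone, homogeneous and subadditive, and hence convex \cite{LR83}. Also $\omega(0,b,c)=b+c$. Define $\MM(n^a,n^b,n^c)=n^{\omega(a,b,c)}$. Multiplying one argument of $\MM$ by $x\ge1$ multiplies its value by at most $x$. A product with dimensions $p,q,q'\le\poly(n)$ takes $\hO(\MM(p,q,q'))$ operations. This bound is uniform over the shapes, as one sees by rounding $a,b,c$ up to a fine finite grid.

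\begin{lemma}\label{lem:convex}
\emph{(a)} If $1\le t\le n^{2(1-r)/3}$, then $t\cdot\MM(n^r\sqrt t,\,n/t,\,n/t)\le n^{\omega(r)}$.

\emph{(b)} If $1\le t\le n^r$, then $t^2\cdot\MM(n^r/t,\,n/t,\,n/t)\le n^{\omega(r)}$.
\end{lemma}
\begin{proof}
Write $t=n^x$. The two exponents are $x+\omega(r+x/2,1-x,1-x)$ and $2x+\omega(r-x,1-x,1-x)$. Both are convex in $x$ and equal $\omega(r)$ at $x=0$, so it suffices to check the other endpoint. In (a), at $x=2(1-r)/3$ all three arguments equal $(1+2r)/3$. Since $\omega\ge2$, the exponent is
\[
\frac{2(1-r)+(1+2r)\omega}{3}\le\frac{(2+r)\omega}{3}\le\frac{\omega(r,1,1)+\omega(1,r,1)+\omega(1,1,r)}{3}=\omega(r).
\]
In (b), at $x=r$ the exponent is $2r+2(1-r)=2\le\omega(r)$.
\end{proof}

\paragraph{Distance Products.}
The distance product of $A$ and $B$ is given by $(A\star B)_{ij}=\min_k\{A_{ik}+B_{kj}\}$. An $\alpha$-approximation of a value $x$ is a value in $[x,\alpha x]$.

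\begin{theorem}[\cite{AGM97,Z02}]\label{thm:star}
Let $A$ be $p\times q$ and $B$ be $q\times q'$, let $0<\eta\le1$, and assume $p,q,q',K,1/\eta\le\poly(n)$. The following can be done deterministically.
\begin{enumerate}
\item[(a)] If the finite entries are in $\{0,1,\dots,K\}$, compute $A\star B$ in $\hO(K\cdot\MM(p,q,q'))$ time.
\item[(b)] If the finite entries are in $\{0\}\cup[1,\poly(n)]$, compute an entrywise $(1+\eta)$-approximation of $A\star B$ in $\hO(\MM(p,q,q')/\eta)$ time.
\item[(c)] In a $q$-vertex digraph with weights in $[1,\poly(n)]$, compute $(1+\eta)$-approximations of all distances, by repeated squaring, in $\hO(\MM(q,q,q)/\eta)$ time.
\end{enumerate}
\end{theorem}

We need a variant in which the multiplicative error applies only to the second factor.

\begin{lemma}\label{lem:mixed}
Let $A,B,\eta$ be as above. Suppose the finite entries of $A$ lie in an interval of length $\Delta$, and those of $B$ lie in $[0,D]$. Let $1\le g\le\poly(n)$ and $1\le D/\Delta\le\poly(n)$. In $\hO(\MM(pg,q,q')/\eta)$ time one can compute a matrix $C\ge A\star B$ such that for all $i,j,k$,
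\[
C_{ij}\le A_{ik}+(1+\eta)B_{kj}+\eta\Delta/g .
\]
\end{lemma}
\begin{proof}
After a shift, the interval is $[0,\Delta]$. Do the following for each $\theta=2^m\Delta/g$ with $0\le m\le\lceil\log(gD/\Delta)\rceil$. Replace row $i$ of $A$ by at most $2g$ rows $(i,a)$, for integers $0\le a\le\Delta/\theta$. Entry $k$ of row $(i,a)$ is $A_{ik}-a\theta$ if this number is in $[0,\theta)$, and $\infty$ otherwise. Replace the entries of $B$ that exceed $\theta$ by $\infty$. Round all entries up to multiples of $\eta\theta/4$, and apply Theorem~\ref{thm:star}(a) with $K=\lceil4/\eta\rceil$. Add $a\theta$ back to row $(i,a)$ of the result.

Let $C_{ij}$ be the minimum over all $a$ and $\theta$. We only rounded up, so $C\ge A\star B$. Given $k$ with $A_{ik},B_{kj}$ finite, consider the least $\theta\ge B_{kj}$. It satisfies $\theta\le\max\{2B_{kj},\Delta/g\}$, and the two roundings add at most $\eta\theta/2$.
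\end{proof}

\paragraph{Witnesses.}
Within the bounds of Theorem~\ref{thm:star}(a,b) one can also find, for every finite output entry $C_{ij}$, an index $k$ with $A_{ik}+B_{kj}\le C_{ij}$ \cite{GM93,Z02}. The same therefore holds for Lemma~\ref{lem:mixed}.

\paragraph{Reducing the Weights.}
If $\eps<1/n$, then Dijkstra's algorithm from every source takes $O(n^2/\eps)$ time, so assume $\eps\ge1/n$. For each power of two $1\le D\le2nW$, delete the edges heavier than $D$, and round the other weights up to multiples of $\eps D/(2n)$. No distance decreases, and distances in $(D/2,D]$ grow by a factor of at most $1+\eps$. We solve each of these $O(\log(nW))$ instances, take the minimum, and rescale $\eps$ by a constant. Hence we may assume from now on that the weights are integers in $\{1,\dots,M\}$, with $M=\poly(n)$.

\section{Ordered Partitions for Thin Paths}\label{sec:part}

Let $G$ be a digraph and let $\rho>0$. A vertex $x$ is a \emph{$\rho$-bridge} of a path $P$ if there are $p,q\in P$, with $p$ not later than $q$, such that $d(p,x)<\rho$ and $d(x,q)<\rho$. The path is \emph{$(\rho,b)$-thin} if it has at most $b$ such bridges. A subpath of a $(\rho,b)$-thin path is also $(\rho,b)$-thin.

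Given an ordered partition of a vertex set, an edge is \emph{forward} if it leads to a later part, and \emph{backward} if it leads to an earlier part. A path is \emph{monotone} if it has no backward edge. A monotone path meets each part in a (possibly empty) subpath.

\subsection{Splitting One Set}

Let $k=\lceil2^{\sqrt{\log n\log\log n}}\rceil$, $\delta=\rho/k$, and $z=\lceil c_0k^2\ln n\rceil$ for a large constant $c_0$. Fix $X\subseteq V$, let $N=|X|$, and put $h(u,v)=\min\{d_X(u,v),\rho\}$. Algorithm~\ref{alg:split} computes an ordered partition of $X$.\footnote{The reals $\tau$ and $R$ matter only through comparisons with $\poly(n)$ thresholds, so it is enough to generate $O(\log n)$ of their bits in expectation.}

\begin{algorithm}[ht]
\caption{$\texttt{Split}(X)$}\label{alg:split}
\begin{algorithmic}[1]
\STATE Draw a multiset $Z$ of $z$ independent uniform vertices of $X$. Set $\phi(v)=\frac1z\sum_{x\in Z}(h(v,x)-h(x,v))$.
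\STATE Draw $\tau$ uniformly from $[0,\delta)$. Divide $X$ into \emph{slabs} according to the index $\lfloor(\phi(v)+\tau)/\delta\rfloor$. For $v$ in a slab $Y$, denote $\cB(v)=\{x\in Y:d_Y(v,x)\le\delta\}$.
\STATE Draw a new multiset $Z'$ in the same way as $Z$. Set $\mu(v)=1+k^2|Z'\cap\cB(v)|/z$, counting multiplicities. The \emph{class} of $v$ is $\lfloor\log\mu(v)\rfloor$.
\STATE List each slab $Y$ by increasing class, in uniformly random order within a class. Draw $R$ uniformly from $[0,\delta]$. The \emph{center} of $v\in Y$ is the first $c$ in the list with $d_Y(c,v)\le R$.
\STATE Vertices with a common center form a part. Order the parts by increasing slab index, and within a slab by the \emph{reverse} list order of their centers.
\STATE Break every part with more than $256N/k$ vertices into singletons, and return the ordered partition.
\end{algorithmic}
\end{algorithm}

For $u,v,x\in X$ define
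\[
\sigma_x(u,v)=\big[h(u,v)+h(v,x)-h(u,x)\big]+\big[h(x,u)+h(u,v)-h(x,v)\big].
\]
Since $h$ satisfies the triangle inequality, each bracket lies in $[0,2\rho]$. By the definition of $\phi$,
\begin{equation}\label{eq:slack}
0\le\frac1z\sum_{x\in Z}\sigma_x(u,v)=2h(u,v)+\phi(v)-\phi(u).
\end{equation}
Let $\cE$ be the event, determined by lines 1--3, that the following hold for every $u\in X$.
\begin{enumerate}
\item[(E1)] $\sum_{x\in X}\sigma_x(u,v)\le6\delta N$ for all $v\in\cB(u)$.
\item[(E2)] $\mu(u)$ is within a factor of 2 of $1+k^2|\cB(u)|/N$.
\end{enumerate}

\begin{claim}\label{claim:sample}
$\Pr[\cE]\ge1-n^{-3}$.
\end{claim}
\begin{proof}
Fix a pair $u,v\in X$ with $\sum_{x\in X}\sigma_x(u,v)>6\delta N$. The terms lie in $[0,4k\delta]$. By the Chernoff bound, the sample average in \eqref{eq:slack} exceeds $3\delta$, except with probability $e^{-\Omega(z/k)}$. On the other hand, $v\in\cB(u)$ implies $h(u,v)\le\delta$ and $\phi(v)-\phi(u)\le\delta$, so that this average is at most $3\delta$.

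For (E2), condition on the slabs and let $\pi=|\cB(u)|/N$. By the Chernoff bound, $|Z'\cap\cB(u)|/z$ differs from $\pi$ by at most $(\pi+k^{-2})/2$, except with probability $2e^{-\Omega(z/k^2)}$. A union bound over pairs and vertices completes the proof.
\end{proof}

The next claim is the source of the square root. A thin path may cross about $k$ slabs, but its balls contain only $O(N/k)$ vertices altogether.

\begin{claim}\label{claim:tube}
Assume $\cE$. If $P$ is a $(\rho,N/k)$-thin path in $G[X]$ with $w(P)\le\delta$, then $\big|\bigcup_{p\in P}\cB(p)\big|\le25N/k$.
\end{claim}
\begin{proof}
Let $U$ consist of the vertices of the union that are not $\rho$-bridges of $P$. For each $x\in U$ fix $p_x\in P$ with $x\in\cB(p_x)$. Take $x,y\in U$, possibly equal, with $p_x$ not later than $p_y$. Then $h(p_x,y)\le w(P)+\delta\le2\delta$. Since $d(p_x,x)\le\delta<\rho$ and $x$ is not a bridge, we have $d(x,p_y)\ge\rho$, and so $h(x,p_y)=\rho$. The first bracket of $\sigma_y(p_x,x)$ and the second bracket of $\sigma_x(p_y,y)$ give
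\[
\sigma_y(p_x,x)\ge h(x,y)-2\delta,\qquad\sigma_x(p_y,y)\ge\rho-h(x,y).
\]
Hence $\sigma_y(p_x,x)+\sigma_x(p_y,y)\ge\rho-2\delta\ge\rho/2$. This inequality is symmetric in $x$ and $y$, so it holds for all ordered pairs. Summing it and using (E1),
\[
|U|^2\cdot\frac\rho2\le2\sum_{x\in U}\sum_{y\in X}\sigma_y(p_x,x)\le12\,\delta N|U| .
\]
Thus $|U|\le24N/k$. The bridges add at most $N/k$ vertices.
\end{proof}

Let $H(m)=\sum_{i=1}^m1/i$, with $H(0)=0$. Let $J=O(\log n)$ bound the number of classes.

\begin{claim}\label{claim:carve}
Fix the outcome of lines 1--3, and let $Q$ be a path inside a slab $Y$. In the partition of line 5, the expected number of backward edges of $Q$ is at most $JH(n)w(Q)/\delta$. The expected number of forward edges is at most $JH(n)(1+w(Q)/\delta)$.
\end{claim}
\begin{proof}
Fix a class $j$. Let $\cA_R(v)$ be the set of $c\in Y$ of class $j$ with $d_Y(c,v)\le R$, and let $f_R(v)=H(|\cA_R(v)|)$. For an edge $e=(u,v)$ of $Q$, consider the first vertex of $\cA_R(u)\cup\cA_R(v)$ in the list, if there is one. Call $e$ \emph{$j$-backward} if this vertex is not in $\cA_R(v)$, and \emph{$j$-forward} if it is not in $\cA_R(u)$.

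If $e$ is backward, then the center of $u$ precedes the center of $v$ in the list, so $e$ is $j$-backward for the class $j$ of the center of $u$. Likewise, a forward edge is $j$-forward for the class $j$ of the center of $v$.

Condition on $R$, and let $a=|\cA_R(u)\cup\cA_R(v)|\le|\cA_{R+w(e)}(v)|$. If $a>0$, the two events have probabilities $(a-|\cA_R(v)|)/a$ and $(a-|\cA_R(u)|)/a$. Since $(a-m)/a\le H(a)-H(m)$ for $0\le m\le a$, in all cases
\begin{align*}
\Pr[e\text{ is $j$-backward}\mid R]&\le f_{R+w(e)}(v)-f_R(v),\\
\Pr[e\text{ is $j$-forward}\mid R]&\le\big(f_{R+w(e)}(v)-f_R(v)\big)+\big(f_R(v)-f_R(u)\big).
\end{align*}
The values of $f$ lie in $[0,H(n)]$, so
\[
\Ex_R\big[f_{R+w(e)}(v)-f_R(v)\big]=\frac1\delta\Big(\int_\delta^{\delta+w(e)}f_t(v)\,dt-\int_0^{w(e)}f_t(v)\,dt\Big)\le\frac{H(n)w(e)}{\delta}.
\]
The terms $f_R(v)-f_R(u)$ telescope along $Q$ to at most $H(n)$. Now sum over edges and classes.
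\end{proof}

\begin{lemma}\label{lem:split}
$\texttt{Split}(X)$ takes expected time $\tO(k^2N^2)$. There is $\gamma=O(\log^2n)$, $\gamma\ge2$, such that every $(\rho,N/k)$-thin path $P$ in $G[X]$ with $w(P)\le\delta$ satisfies
\begin{enumerate}
\item[(a)] $\Pr[P\text{ is not monotone}]\le n^{-3}+\gamma\, w(P)/\delta$;
\item[(b)] $\Ex\big[\mathbf 1_{\{P\text{ is monotone}\}}\cdot\sum_{X'}\sqrt{|X'|+N/k^2}\,\big]\le\gamma\sqrt N$, where $X'$ ranges over the parts that meet $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lines 1--3 need $O(z)$ runs of Dijkstra's algorithm, from and to the sampled vertices. For line 4, run Dijkstra's algorithm from the vertices $c$ of $Y$ in list order. Scan a vertex $v$ only if $d_Y(c,v)<d_Y(c',v)$ for all earlier $c'$. If $v$ has this property, then so does every vertex on a shortest path from $c$ to $v$, so the pruned search does reach $v$. The center of $v$ is among the vertices $c$ that scan it. Each class is in random order, so it causes at most $H(n)$ scans of $v$ in expectation. Line 4 thus takes expected time $\tO(N^2)$.

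Assume $\cE$. Let $X'$ be a part of line 5, with center $c$, and let $v\in X'$. Then $X'\subseteq\cB(c)$. Since $d_Y(v,v)\le R$, the class of $c$ is at most that of $v$, and so $\mu(c)\le2\mu(v)$. By (E2),
\begin{equation}\label{eq:size}
|X'|+N/k^2\le8\big(|\cB(v)|+N/k^2\big).
\end{equation}
For $v\in P$ this is at most $208N/k$, by Claim~\ref{claim:tube}. Hence line 6 breaks no part that meets $P$.

By \eqref{eq:slack}, an edge $e=(u,v)$ has $\phi(u)-\phi(v)\le2w(e)$. So it leads to an earlier slab with probability at most $2w(e)/\delta$. Together with Claims~\ref{claim:sample} and~\ref{claim:carve}, this proves (a).

For (b), fix an outcome of lines 1--3 in which $\cE$ holds and no edge of $P$ leads to an earlier slab. Since $|\phi|\le k\delta$, there are at most $3k$ slabs. For each slab $Y$ that meets $P$, let $m_Y=\max_{v\in P\cap Y}|\cB(v)|$. Balls in different slabs are disjoint, so $\sum_Ym_Y\le25N/k$ by Claim~\ref{claim:tube}. By the Cauchy--Schwarz inequality,
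\[
\sum_Y\sqrt{m_Y+N/k^2}\le\sqrt{3k\cdot28N/k}\le10\sqrt N .
\]
If $P$ is monotone, the number of parts met by the subpath $P\cap Y$ is one more than its number of forward edges. By Claim~\ref{claim:carve} and \eqref{eq:size}, the conditional expectation in (b) is at most $(1+2JH(n))\cdot\sqrt8\cdot10\sqrt N$. Outcomes in which $\cE$ fails contribute at most $n^{-3}\cdot N\sqrt{2N}\le\sqrt N$.
\end{proof}

\subsection{The Recursive Construction}

Let $T=2^\ell$, and let $(V_1,\dots,V_T)$ be an ordered partition of $V$, with empty parts allowed. Place the parts, in order, at the leaves of a complete binary tree. For $0\le i\le\ell$, a \emph{level-$i$ block} is the union of the parts below a node of depth $i$. We say that the partition \emph{$\Lambda$-serves} a path if the path is monotone and, for every $i$, meets at most $\Lambda\cdot2^{i/2}$ of the $2^i$ level-$i$ blocks.

\begin{theorem}\label{thm:partition}
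There is $\Lambda=\Lambda(n)=2^{O(\sqrt{\log n\log\log n})}$ with the following property. Given a weighted digraph, $\rho>0$ and $T=2^\ell\le n$, one can sample in $\hO(n^2)$ time an ordered partition $(V_1,\dots,V_T)$ of $V$, with parts of size at most $2n/T$, such that every $(\rho,\frac n{\Lambda T})$-thin path of length at most $\rho/\Lambda$ is $\Lambda$-served with probability at least $1/2$.
\end{theorem}
\begin{proof}
Start with the single set $V$. In each round, replace every set $X$ of size more than $n/T$ by $\texttt{Split}(X)$. Each new set is a singleton or has at most $256|X|/k$ vertices. So there are at most $L=\lceil\log n/\log(k/256)\rceil$ rounds, and the expected time is $\tO(k^2n^2)$. The sets created along the way form a \emph{recursion tree}. Put $\Lambda=\lceil32k\gamma^L\rceil$, which has the stated magnitude.

Scan the final sets in order and merge them, closing the current part as soon as it has at least $n/T$ vertices. This gives at most $T$ parts, each of size at most $2n/T$. Append empty parts to reach $T$.

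Fix a path $P$ as in the statement, and let $\cM_j$ be the event that it is monotone after $j$ rounds. Given $\cM_j$, the path meets the sets of that moment in disjoint subpaths. Lemma~\ref{lem:split} applies to each subpath whose set $X$ is split next, because $\frac n{\Lambda T}\le|X|/k$ and $\rho/\Lambda\le\delta$. By part (a) of the lemma, and since $L\gamma\le\gamma^L$,
\[
\Pr[\cM_L\text{ fails}]\le L\,(n^{-2}+\gamma k/\Lambda)\le1/8 .
\]

For a set $X'$ with parent $X$ in the recursion tree, let $\nu(X')=|X'|+|X|/k^2$, and let $\nu(V)=n$. Define
\[
\Psi_j=\mathbf 1_{\cM_j}\cdot\sum_{X\text{ of depth }j,\ X\cap P\ne\emptyset}\sqrt{\nu(X)} .
\]
Condition on the first $j$ rounds and apply part (b) of the lemma to each set that is split. As $|X|\le\nu(X)$, we get $\Ex[\Psi_{j+1}]\le\gamma\,\Ex[\Psi_j]$. Hence $\Ex[\sum_j\Psi_j]\le2\gamma^L\sqrt n$. By Markov's inequality, $\sum_j\Psi_j\le16\gamma^L\sqrt n$ with probability at least $7/8$. Suppose that this bound and $\cM_L$ both hold. Then every $\cM_j$ holds, and $P$ remains monotone after the merging.

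Level 0 has only one block, so fix $1\le i\le\ell$ and let $m=n/2^i\ge n/T$. The maximal sets of size at most $m$ in the recursion tree partition $V$. Each has a parent of size more than $m$, and thus has $\nu\ge m/k^2$. So the number of them that meet $P$ is at most
\[
16\gamma^L\sqrt n\cdot k/\sqrt m=16k\gamma^L2^{i/2}.
\]
Each of these sets is a union of consecutive final sets, with at most $m$ vertices in all. Every level-$i$ block before the last nonempty one has at least $m$ vertices. Hence each of these sets meets at most two level-$i$ blocks, and $P$ is $\Lambda$-served.

Finally, if the running time exceeds eight times the bound on its expectation, stop and output any balanced partition. The total failure probability is at most $3/8$.
\end{proof}

\section{Multi-Source Shortest Paths in Directed Graphs}\label{sec:dir}

For the analysis, fix a shortest path $P_{uv}$ for every pair with $d(u,v)<\infty$. Let $\xi=\eps/(12(1+\log n))$. Let $2^{\ell^*}$ be the largest power of two that is at most $\min\{n^r,n^{2(1-r)/3}\}$.

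\subsection{Thin Paths}

We first handle thin paths of length at most $D$ that start in a set $S'$. Given an integer $0\le\ell\le\ell^*$, put
\[
T=2^\ell,\qquad\rho=\xi D,\qquad\lambda=\rho/\Lambda,\qquad\eta=\frac{\xi}{5\Lambda^2(\ell+2)} .
\]
Algorithm~\ref{alg:thin} keeps an $S'\times V$ matrix $F$ of estimates, which only decrease. It works in stages. During stage $j$, an entry of $F$ is \emph{active} if it lies in $[j\lambda,\,j\lambda+2\rho]$.

\begin{algorithm}[ht]
\caption{$\texttt{Thin}(G,S',D,\ell)$}\label{alg:thin}
\begin{algorithmic}[1]
\STATE Sample $\lceil6\log n\rceil$ independent partitions by Theorem~\ref{thm:partition}, with parameters $\rho$ and $T$.
\STATE Set $F(s,s)=0$ for $s\in S'$, and set all other entries to $\infty$.
\FOR{stage $j=0,1,\dots,\lfloor D/\lambda\rfloor$}
\STATE Run $\texttt{Sweep}(V)$ on each of the partitions.
\STATE Run $\texttt{Relax}(V,V,1)$.
\ENDFOR
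\RETURN $F$.
\end{algorithmic}
\end{algorithm}

The three operations are as follows. In \eqref{eq:relax} and \eqref{eq:close}, $F(s,x)$ is any entry that is active when the operation starts, and $F'$ is the matrix when it ends.

\begin{itemize}
\item $\texttt{Relax}(U,U',g)$ applies Lemma~\ref{lem:mixed} with $\Delta=2\rho$. The first factor holds the active entries of $F$ in $S'\times U$. The second holds the weights of the edges from $U$ to $U'$ that are at most $D$. All other entries are $\infty$. The product is used to lower the entries of $F$ in $S'\times U'$. For every such edge $(x,y)$,
\begin{equation}\label{eq:relax}
F'(s,y)\le F(s,x)+(1+\eta)w(x,y)+2\eta\rho/g .
\end{equation}

\item $\texttt{Close}(U)$, for a part $U$, ensures that for all $x,y\in U$ with $d_U(x,y)\le\lambda$,
\begin{equation}\label{eq:close}
F'(s,y)\le F(s,x)+(1+\eta)d_U(x,y)+2\eta\rho/2^{\ell/2}.
\end{equation}
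We use the cheaper of two implementations. The first runs Dijkstra's algorithm in $G[U]$ for each $s\in S'$, starting from the labels $F(s,\cdot)$. The second computes $(1+\eta/3)$-approximations of $d_U$ by Theorem~\ref{thm:star}(c). It then treats them as edge weights in $\texttt{Relax}(U,U,2^{\ell/2})$, with $\eta/3$ in place of $\eta$.

\item $\texttt{Sweep}(U)$, for a level-$i$ block $U$, runs $\texttt{Close}(U)$ if $i=\ell$. Otherwise, let $U_1,U_2$ be its two child blocks, in order. It runs $\texttt{Sweep}(U_1)$, then $\texttt{Relax}(U_1,U_2,2^{i/2})$, and then $\texttt{Sweep}(U_2)$.
\end{itemize}

Every finite entry $F(s,v)$ is at least the length of some walk from $s$ to $v$. So $F(s,v)\ge d(s,v)$ at all times.

\begin{claim}\label{claim:thin}
With probability at least $1-n^{-3}$, the output has $F(s,v)\le d(s,v)+\xi D$ for all $s\in S'$ and $v\in V$ such that $d(s,v)\le D$ and $P_{sv}$ is $(\rho,\frac n{\Lambda T})$-thin.
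\end{claim}
\begin{proof}
For such a path $P=P_{sv}$, let the segment $P_j$ consist of its vertices $x$ with $j\lambda\le d(s,x)<(j+1)\lambda$. A nonempty segment is a thin subpath of length less than $\rho/\Lambda$. There are at most $n^3$ nonempty segments over all pairs. So with probability at least $1-n^{-3}$, each of them is $\Lambda$-served by one of the sampled partitions. Assume this, and choose such a partition for each segment of $P$.

Cut $P$ into consecutive \emph{pieces}, and assign each piece to an operation as follows. In the first two cases the operation belongs to the stage-$j$ sweep of the partition chosen for $P_j$.
\begin{itemize}
\item A nonempty intersection of $P_j$ with a part $U$ is assigned to $\texttt{Close}(U)$.
\item An edge of $P_j$ between two parts is assigned to the $\texttt{Relax}$ of their lowest common ancestor block.
\item The edge of $P$ leaving $P_j$ is assigned to line 5 of stage $j$.
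\end{itemize}
A sweep is an in-order traversal and $P_j$ is monotone. Hence these operations are executed in the same order in which their pieces appear on $P$.

Charge each piece $\eta$ times its length, plus the additive term in \eqref{eq:relax} or \eqref{eq:close}. For a level-$i$ block this term is $2\eta\rho/2^{i/2}$. A block is assigned at most one piece of $P_j$, and only if it meets $P_j$. So each level contributes at most $2\eta\rho\Lambda$ per stage, and line 5 contributes at most $2\eta\rho$. There are at most $2\Lambda/\xi$ stages, so the total charge is at most
\[
\eta D+\frac{2\Lambda}{\xi}\cdot2\eta\rho\Lambda(\ell+2)\le5\eta\Lambda^2(\ell+2)D=\rho .
\]

We show by induction that after the operation of a piece ending at $y$, the difference $F(s,y)-d(s,y)$ is at most the total charge up to and including that piece. Initially $F(s,s)=d(s,s)$. Let the next piece lead from $x\in P_j$ to $y$. When its operation starts, the induction hypothesis gives
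\[
j\lambda\le d(s,x)\le F(s,x)\le d(s,x)+\rho\le j\lambda+2\rho .
\]
So $F(s,x)$ is active, and \eqref{eq:relax} or \eqref{eq:close} applies. The length of the piece is $d(s,y)-d(s,x)$, which completes the step. The last piece ends at $v$.
\end{proof}

\begin{claim}\label{claim:time}
Suppose that $|S'|=\hO(2^\ell)$, or that $\ell=\ell^*$ and $|S'|\le n^r$. Then Algorithm~\ref{alg:thin} takes $\hO(n^{\omega(r)}/\xi^2)$ time.
\end{claim}
\begin{proof}
In both cases $|S'|=\hO(n^r)$. Consider one sweep and a level $i<\ell$, and let $t=2^i$. The level has $t$ blocks, each of size at most $2n/t$. By Lemmas~\ref{lem:mixed} and~\ref{lem:convex}(a), its $\texttt{Relax}$ operations cost
\[
\hO\big(t\cdot\MM(n^r\sqrt t,n/t,n/t)/\eta\big)=\hO(n^{\omega(r)}/\eta).
\]
The case $t=1$ also covers line 5.

If $|S'|=\hO(T)$, the first implementation of $\texttt{Close}$ costs $O(|S'|\cdot T\cdot(n/T)^2)=\hO(n^2)$ over all parts. This includes the case $\ell=\ell^*$ when $r\le2(1-r)/3$. In the remaining case $T=\Theta(n^{2(1-r)/3})$, and so $n/T=\Theta(n^r\sqrt T)$. Both steps of the second implementation then obey the displayed bound with $t=T$.

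There are $\hO(1/\xi)$ stages, each with $O(\log n)$ sweeps, and $1/\eta=\hO(1/\xi)$. Sampling the partitions takes $\hO(n^2)$ time.
\end{proof}

\subsection{General Paths}

Algorithm~\ref{alg:main} treats a sequence of growing random source sets, and finally $S$ itself. For $s\in S_\ell$ and $v\in V$, the entry $F_\ell(s,v)$ estimates $d(s,v)$, and $\bar F_\ell(s,v)$ estimates $d(v,s)$.

\begin{algorithm}[ht]
\caption{$\texttt{Directed-ASP}(G,S,\eps)$}\label{alg:main}
\begin{algorithmic}[1]
\STATE For $0\le\ell\le\ell^*$, let $S_\ell$ consist of $\lceil5\Lambda2^\ell\ln n\rceil$ independent uniform vertices. Let $S_{\ell^*+1}=S$.
\STATE Compute $F_0$ and $\bar F_0$ exactly, by Dijkstra's algorithm.
\FOR{$\ell=0,1,\dots,\ell^*$}
\STATE Let $F_{\ell+1}(s,v)$ be a $(1+\xi)$-approximation of $\min_{x\in S_\ell}\{\bar F_\ell(x,s)+F_\ell(x,v)\}$, for all $s\in S_{\ell+1}$ and $v\in V$.
\STATE For each power of two $1\le D\le2nM$, set $F_{\ell+1}\leftarrow\min\{F_{\ell+1},\texttt{Thin}(G,S_{\ell+1},D,\ell)\}$.
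\STATE Compute $\bar F_{\ell+1}$ in the same way in the reverse graph, exchanging $F_\ell$ and $\bar F_\ell$.
\ENDFOR
\RETURN $F_{\ell^*+1}$.
\end{algorithmic}
\end{algorithm}

\begin{claim}\label{claim:stretch}
With probability at least $1-n^{-2}$, for every $0\le\ell\le\ell^*+1$ the entries of $F_\ell$ and $\bar F_\ell$ are $(1+6\xi)^\ell$-approximations of the corresponding distances.
\end{claim}
\begin{proof}
The sample $S_\ell$ misses a fixed set of more than $n/(\Lambda2^\ell)$ vertices with probability at most $n^{-5}$. Take a union bound over both directions, all pairs, and the $O(\log^2n)$ choices of $(\ell,D)$. With probability at least $1-n^{-2}$, the conclusion of Claim~\ref{claim:thin} holds in every call, and $S_\ell$ contains a $\xi D$-bridge of every $P_{uv}$ that is not $(\xi D,\frac n{\Lambda2^\ell})$-thin. Assume this.

No estimate is below the true distance. We prove the upper bound by induction on $\ell$; it holds for $\ell=0$. Let $s\in S_{\ell+1}$ and $0<d(s,v)<\infty$, and choose $D$ with $D/2<d(s,v)\le D$. If $P_{sv}$ is $(\xi D,\frac n{\Lambda2^\ell})$-thin, line 5 gives an estimate of at most $(1+2\xi)d(s,v)$.

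Otherwise, some $x\in S_\ell$ is a $\xi D$-bridge of $P_{sv}$, witnessed by vertices $p,q$ of the path. Replacing the subpath from $p$ to $q$ by a detour through $x$ shows that
\[
d(s,x)+d(x,v)\le d(s,v)+2\xi D\le(1+4\xi)d(s,v).
\]
Line 4 then gives an estimate of at most $(1+\xi)(1+6\xi)^\ell(1+4\xi)d(s,v)\le(1+6\xi)^{\ell+1}d(s,v)$. The argument for $\bar F_{\ell+1}$ is the same.
\end{proof}

Since $\ell^*\le\log n$, the final approximation factor is at most $e^{\eps/2}\le1+\eps$. Line 2 takes $\hO(n^2)$ time. Line 4 is a product with dimensions $\hO(n^r)\times\hO(n^r)\times n$, and takes $\hO(n^{\omega(r)}/\xi)$ time by Theorem~\ref{thm:star}(b). There are $O(\log^2n)$ calls to $\texttt{Thin}$, and each satisfies the hypothesis of Claim~\ref{claim:time}.

\paragraph{Reporting paths.}
With each finite estimate we store a permanent record of a walk whose length is at most that estimate. A new estimate comes from joining two walks, each of which is an edge or already has a record. They are identified by a witness of a product, or by a step of Dijkstra's algorithm. If both walks are nonempty, the new record points to the two of them. Otherwise we reuse an existing record. A record of a walk with $m\ge1$ edges thus unfolds into a full binary tree with $m$ leaves, and the walk can be listed in $O(m)$ time.

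Accounting for the reduction of weights in Section~\ref{sec:prel}, we have proved our main result.

\begin{theorem}\label{thm:main}
Let $G=(V,E,w)$ be a directed graph with $n$ vertices and weights in $[1,W]$. Let $S\subseteq V$ have size $n^r$, for a constant $0<r\le1$, and let $0<\eps<1$. There is a randomized algorithm with running time
\[
n^{\omega(r)+o(1)}\cdot\eps^{-2}\cdot\log W
\]
that, with probability at least $1-n^{-2}$, outputs $(1+\eps)$-approximations of all distances in $S\times V$. For each pair with a finite estimate, a walk whose length is at most the estimate can be reported in time proportional to its number of edges.
\end{theorem}

Regarding the error probability, a pair relies on only one of the rounded instances, so at most $n^2$ instances need to succeed. Estimates are never too small, so we run each instance twice and take the minimum. Each instance then fails with probability at most $n^{-4}$.

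For constant $\eps$, polynomial weights and $r\le1/2$, the running time is $n^{2+o(1)}$ by \cite{Uzn26}. This is almost linear in the size of a dense input. We do not know whether the algorithm can be made deterministic, or whether $\eps^{-2}$ can be replaced by $\eps^{-1}$. The next section achieves both for undirected graphs.

\section{Improved ASP for $S\times V$ in Undirected Graphs}\label{sec:undir}

Let $G$ be undirected, with weights in $\{1,\dots,M\}$, and let $\eta\le1/2$ be a power of two with $1/\eta\le\poly(n)$. An edge has \emph{type} $i$ if its weight is in $[2^i,2^{i+1})$. There are $I=\lfloor\log M\rfloor+1$ types. Write $\lceil a\rceil_i$ for $a$ rounded up to a multiple of $\eta2^i$.

\paragraph{Clusters.}
For each $i$, consider the unweighted graph of the type-$i$ edges. Pick a vertex, and grow BFS balls $B_0\subseteq B_1\subseteq\cdots$ around it. Stop at the first $j$ with $|B_{j+1}|\le2|B_j|$; note that $j\le\log n$. Form a \emph{cluster} of type $i$ with vertex set $B_{j+1}$ and with all edges that have an endpoint in $B_j$. Delete $B_j$, and repeat in the remaining graph.

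This takes $\tO(n^2)$ time in all. Every edge belongs to exactly one cluster. Any two vertices of a cluster are joined by a path of at most $2\log n+2$ of its edges. The deleted balls of one type are disjoint, so the numbers of vertices $|C|$ of all clusters $C$ sum to at most $N=2nI$.

\paragraph{The search from one source.}
Algorithm~\ref{alg:search} is Dijkstra's algorithm with rounded and postponed relaxations. Besides vertices, its queue holds \emph{requests}. For a cluster $C$ of type $i$, the request $(C,j)$ has key $(j+1)2^i$ and carries a set of vertices of $C$.

\begin{algorithm}[ht]
\caption{$\texttt{Search}(s)$}\label{alg:search}
\begin{algorithmic}[1]
\STATE Set $y(s)=0$ and $y(v)=\infty$ for $v\ne s$. Put all vertices in a priority queue, keyed by $y$.
\WHILE{the least key is finite}
\STATE Extract an item with the least key.
\IF{it is a vertex $u$}
\STATE For each cluster $C\ni u$, of type $i$ say, add $u$ to the request $(C,\lfloor y(u)/2^i\rfloor)$, creating it if needed.
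\ELSE
\STATE It is a request $(C,j)$, with $C$ of type $i$. For each $u$ in it and each edge $\{u,v\}$ of $C$, set $y(v)\leftarrow\min\{y(v),\lceil y(u)\rceil_i+\lceil w(u,v)\rceil_i\}$.
\ENDIF
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{claim}\label{claim:search}
At the end, $d(s,v)\le y(v)\le(1+2\eta)d(s,v)$ for all $v$. The search extracts $O(\log n)$ requests for each cluster.
\end{claim}
\begin{proof}
A vertex $u$ joins only requests with key larger than $y(u)$. A request $(C,j)$ proposes only labels of at least $j2^i+2^i$, which is its own key. So the extracted keys are nondecreasing. It follows that the label of an extracted vertex is final, and that an extracted request is never created again.

Thus every edge at a vertex with a finite label is eventually relaxed using the final label. The two roundings add at most $2\eta2^i\le2\eta\,w(u,v)$. Hence, at the end, both orientations of every edge satisfy
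\[
y(v)\le y(u)+(1+2\eta)w(u,v).
\]
Summing along a shortest path gives the upper bound. The lower bound holds since we only round up. The inequality also shows that finite labels within a type-$i$ cluster differ by at most $(2\log n+2)\cdot2^{i+2}$. So $\lfloor y(u)/2^i\rfloor$ takes $O(\log n)$ values on the cluster.
\end{proof}

A request for $C$ reads and updates $O(|C|)$ labels. So apart from computing the minima in line 7, a search takes $\tO(N)=\tO(n)$ time.

\paragraph{Serving requests together.}
We run all $n^r$ searches, and let a search wait whenever it reaches line 7. Suppose $q$ searches wait on the same cluster $C$ of type $i$, possibly with different values of $j$. Each supplies one row, which has $\lceil y(u)\rceil_i-j2^i$ at the vertices $u$ of its request and $\infty$ elsewhere. We multiply these rows by the matrix of rounded edge weights of $C$, and add the offsets back. In units of $\eta2^i$, all finite entries are integers in $[0,2/\eta]$. By Theorem~\ref{thm:star}(a), this \emph{batch} executes line 7 exactly, for all $q$ searches, in $\hO(\MM(q,|C|,|C|)/\eta)$ time.

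The execution is divided into $O(\log n)$ phases. A phase that starts with $m$ unfinished searches ends when at most $m/2$ remain. During it, let $q_C=\lceil m|C|/(2N)\rceil$. When all unfinished searches are waiting, some cluster $C$ has at least $q_C$ of them, since otherwise fewer than $\sum_Cm|C|/(2N)\le m/2$ would remain. We serve exactly $q_C$ of them in one batch, and let them continue.

\begin{claim}\label{claim:batch}
The batches of one phase take $\hO(n^{\omega(r)}/\eta)$ time.
\end{claim}
\begin{proof}
Fix a cluster $C$ and let $t=n/|C|$. By Claim~\ref{claim:search}, the phase has $O(m\log n/q_C)=\tO(t)$ batches on $C$. Each has $q_C\le\lceil n^r/t\rceil$ rows. If $t\le n^r$, then by Lemma~\ref{lem:convex}(b) they cost
\[
\hO\big(t\cdot\MM(n^r/t,n/t,n/t)/\eta\big)=\hO\big(n^{\omega(r)}/(t\eta)\big).
\]
If $t>n^r$, then $q_C=1$ and they cost $\hO(t|C|^2/\eta)=\hO(n^2/(t\eta))$. Finally, the values $1/t=|C|/n$ sum to at most $2I=O(\log n)$ over all clusters.
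\end{proof}

For approximate distances, take $\eta\in(\eps/4,\eps/2]$ and use the reduction of weights. For exact distances with weights in $\{1,\dots,W\}$, we may assume $W\le n$, as otherwise Dijkstra's algorithm is fast enough. Keep the original weights and take $\eta\in(\frac1{4W},\frac1{2W}]$. Every $\eta2^i$ is then a power of two that is at most 1. So rounding does not change any integer, and the proof of Claim~\ref{claim:search} gives $y(v)=d(s,v)$. This proves the following.

\begin{theorem}\label{thm:undir}
Let $G=(V,E,w)$ be an undirected graph with $n$ vertices and weights in $[1,W]$. Let $S\subseteq V$ have size $n^r$, for a constant $0<r\le1$, and let $0<\eps<1$. There is a deterministic algorithm that outputs $(1+\eps)$-approximations of all distances in $S\times V$ in time
\[
n^{\omega(r)+o(1)}\cdot\eps^{-1}\cdot\log W .
\]
If the weights are integers, the exact distances in $S\times V$ can be computed deterministically in $W\cdot n^{\omega(r)+o(1)}$ time.
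\end{theorem}

\end{document}
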